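\documentclass[12pt]{amsart}
\numberwithin{equation}{section}
\newcommand\R{\mathbf R}
\newcommand\Z{\mathbf Z}
\newcommand\eps{\varepsilon}
\newcommand\dist{\operatorname{dist}}

\newtheorem*{introtheorem}{Theorem \ref{main}}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Totally focal submanifolds]{Compact totally focal submanifolds are isoparametric}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
If $M$ is a compact isoparametric submanifold of $\R^n$, then the critical points of any squared distance function on $M$ are either all nondegenerate or all degenerate; that is, $M$ is totally focal. We prove the converse in every dimension and codimension: a compact connected totally focal submanifold is isoparametric. Carter and West published an argument for this in 1990, in which Terng and Thorbergsson later found a gap. The conclusion fails if $M$ is only assumed to be properly embedded.
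\end{abstract}

\maketitle

\section{Introduction}
Let $M$ be a connected smooth submanifold embedded in $\R^n$, and for $p\in\R^n$ let $L_p(x)=|x-p|^2$, $x\in M$. The point $p$ is a \emph{focal point} if $L_p$ has a degenerate critical point. One calls $M$ \emph{totally focal} if
\begin{enumerate}
\item[(a)] whenever $p$ is a focal point, every critical point of $L_p$ is degenerate.
\end{enumerate}
One calls $M$ \emph{isoparametric} if
\begin{enumerate}
\item[(b)] the normal bundle is flat, and the principal curvatures with respect to each local parallel normal field are constant.
\end{enumerate}
Terng \cite{Te} showed that a compact isoparametric submanifold is a regular leaf of a singular foliation of $\R^n$ by parallel submanifolds. Its focal set is the union of the singular leaves, and it satisfies (a).

Carter and West \cite{CW1} introduced condition (a) and took up the converse. They proved it for hypersurfaces of $\R^n$ in \cite{CW1} and for compact hypersurfaces of spheres in \cite{CW3}, and they treated further special cases in \cite{CW2}. In \cite{CW5} they presented a proof for arbitrary codimension. Terng and Thorbergsson \cite{TT} pointed out that this proof has a gap (see also Cecil's survey \cite{Ce}), and to our knowledge the problem has been open since. The difficulty is that (a) gives no direct information about the normal connection.

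Our use of analyticity follows the work of Cecil, Chi and Jensen \cite{CCJ} on a different problem, the classification of Dupin hypersurfaces with constant Lie curvature. They use the analyticity forced by the Dupin condition to control a hypersurface from a generic open subset. In the compact case they pass to a Dupin submanifold of lower dimension and compare $\Z_2$-Betti numbers. A recent theorem of Wiesendorf \cite{Wi} gives analyticity and tautness for compact Dupin submanifolds without any assumption on multiplicities, and so makes these properties available here. We also pass to submanifolds of lower dimension, the critical manifolds of distance functions. They were studied by Ozawa \cite{Oz}, and Chi \cite{Chi} used them, together with tangent cones of the focal set, in an induction on taut submanifolds. No result of \cite{CW1,CW2,CW3,CW5} is used in our proof.

In Section~\ref{Dupin} we show that a compact totally focal submanifold is Dupin. In Section~\ref{Reduction} we prove that the critical manifolds of a degenerate distance function are totally focal and all have the same focal set. This leads to a group $G$ of permutations of the critical points of the nondegenerate distance functions.

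In Section~\ref{Criterion}, Theorem~\ref{crit} gives a condition on $G$ under which $M$ is isoparametric. In Section~\ref{Compact} we verify this condition by identifying $G$ with a finite Coxeter group, and we obtain the main result:

\begin{introtheorem}
Every compact connected totally focal submanifold embedded in $\R^n$ is isoparametric.
\end{introtheorem}

Remark~\ref{noncompact} describes noncompact, properly embedded, totally focal submanifolds that are not isoparametric.

\section{Totally focal submanifolds and the Dupin condition}\label{Dupin}

Until Remark~\ref{noncompact}, $M\subset\R^n$ is compact, connected and totally focal, of dimension $m\ge1$. We write $\nu$ for its normal bundle and $A_\xi$ for the shape operator of $\xi\in\nu_x$. Homology has coefficients in $\Z_2$, and $\beta(M)$ is the sum of the Betti numbers. A compact submanifold is \emph{taut} if every nondegenerate $L_p$ is a perfect Morse function.

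The \emph{Dupin condition} requires $d\lambda(X^h)=0$ whenever $A_\xi X=\lambda X$, on the part of the unit normal bundle where the multiplicities are locally constant. Here $X^h$ is the horizontal lift of $X$. By the Codazzi equation the condition is automatic for eigenvalues of multiplicity at least two. We use the following part of \cite[Theorem A]{Wi}.

\begin{theorem}[Wiesendorf]\label{W}
A compact connected smooth submanifold embedded in $\R^n$ that satisfies the Dupin condition is locally Nash (hence real analytic and semialgebraic) and taut.
\end{theorem}

\begin{proposition}\label{isDupin}
$M$ satisfies the Dupin condition.
\end{proposition}

\begin{proof}
We apply Sard's theorem as Itoh and Tanaka \cite{IT} do for cut loci. Let $\phi:\nu\to\R^n$ be the map $\phi(\xi)=x+\xi$. For a simple eigenvalue $\lambda$ with unit eigenvector $X$, put $\lambda'=d\lambda(X^h)$. The $\xi$ for which $1$ is a simple eigenvalue form a smooth hypersurface $\Lambda\subset\nu$, along which $X^h$ spans $\ker d\phi$. Thus $\phi|_\Lambda$ has rank $n-1$ where $\lambda'\ne0$ and rank $n-2$ elsewhere.

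Let $\xi\in\Lambda$ and $p=\phi(\xi)$, and let $\xi(t)\in\nu_{x(t)}$ be the integral curve of $X^h$ through $\xi$. The derivative of $\phi(\xi(t))$ is $(1-\lambda)X$, so
\[
\frac d{dt}L_p(x(t))=2\langle\phi(\xi(t))-p,X\rangle=-\lambda'(\xi)t^2+O(t^3).
\]
Hence $\lambda'(\xi)=0$ if $x(0)$ minimizes $L_p$.

Suppose that $\lambda'\ne0$ somewhere. After moving along $X^h$ and rescaling $\xi$, we may assume $\lambda=1$. Then the focal set contains a smooth hypersurface $H$ of $\R^n$. Let $\pi$ be a smooth retraction of a neighborhood onto $H$. For each $p\in H$, a minimum point of $L_p$ is degenerate, by (a). If its nullity is at least two, then $p$ is a critical value of $\pi\circ\phi$. If its nullity is one, then $p$ is a critical value of $\pi\circ\phi|_\Lambda$. This contradicts Sard's theorem.
\end{proof}

So $M$ is analytic, semialgebraic and taut. We use the basic facts on dimension and stratification of semialgebraic sets \cite{BCR} without further comment. In particular, removing a closed semialgebraic set from a manifold preserves connectedness if its codimension is at least two, and simple connectedness if its codimension is at least three.

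It is useful to treat distance functions and height functions together. Let $V=\R^n\times\R$, and put
\[
f_v(x)=a|x|^2-2\langle p,x\rangle\quad\text{for }v=(p,a),\qquad e_x=(x,1).
\]
Thus $f_{e_p}$ differs from $L_p$ by a constant. Let $N=\nu\times\R$ and
\begin{equation}\label{E}
E:N\to V,\qquad E(\xi,a)=(\xi,0)+ae_x\quad(\xi\in\nu_x).
\end{equation}
A point $x\in M$ is critical for $f_v$ exactly when $v=E(\xi,a)$ with $\xi\in\nu_x$. The Hessian is then $2(aI-A_\xi)$, and its nullity equals $\dim\ker dE$. Let $C$ be the critical set of $E$, and put
\[
F=F(M)=E(C),\qquad\Omega=V\setminus F.
\]
The set $F$ is closed and invariant under scalar multiplication.

\begin{lemma}\label{basic}
\begin{enumerate}
\item[(i)] Every $f_v$ is a Morse--Bott function on $M$. If $v\in\Omega$, it is a perfect Morse function.
\item[(ii)] $E^{-1}(F)=C$, and $F$ has codimension at least two in $V$.
\item[(iii)] $\Omega$ is homotopy equivalent to $M$.
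\end{enumerate}
\end{lemma}

\begin{proof}
(i) Squared distance functions on a compact taut submanifold are Morse--Bott \cite{Oz}. This covers $a\ne0$. Let $a=0$ and $v\ne0$, and let $x$ be a critical point. An inversion with center off $M$ and off the hyperplane $f_v=f_v(x)$ preserves tautness \cite{CW0}, and it turns $f_v-f_v(x)$ into a nowhere zero multiple of a function $L_p-\text{const}$. So the critical set contains a submanifold through $x$ whose dimension is the nullity, and $f_v$ is Morse--Bott. The number of critical points is locally constant on $\Omega$ and equals $\beta(M)$ where $a\neq0$, hence everywhere on $\Omega$.

(ii) For $a\ne0$ the first assertion is (a). Let $(\xi,0)\in C$, and suppose that $f_v$, $v=E(\xi,0)$, has a nondegenerate critical point. Then so do all nearby functions, and those with $a\ne0$ are Morse functions. Now $\det A_\xi$ is analytic on $\nu$, and it is not identically zero because $M$ is compact. So there are $\xi'$ arbitrarily close to $\xi$ for which $A_{\xi'}$ has a small nonzero eigenvalue $a'$. Then $E(\xi',a')\in F$, a contradiction.

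It follows that all fibers of $E:C\to F$ have positive dimension. Since $\dim C=n$, we get $\dim F\le n-1$.

(iii) The set $\{(\xi,a):aI-A_\xi>0\}$ has convex fibers over $M$. By (i) and (ii), $E$ maps it diffeomorphically onto $\Omega$.
\end{proof}

Let $V_0(M)$ be the space of all $v$ for which $f_v$ is constant on $M$, and let
\[
k(M)=n+1-m-\dim V_0(M).
\]
By Lemma~\ref{basic}(i), a function $f_v$ with zero Hessian at a critical point is constant. Thus, at every $x$, the Hessians $2(aI-A_\xi)$ form a space of dimension $k(M)$. The common level set through $M$ of the functions $f_v$, $v\in V_0(M)$, is a round sphere or an affine subspace, in which $M$ has codimension $k(M)-1$.

\begin{lemma}\label{round}
The following are equivalent: $k(M)=1$; $M$ is a round sphere; $\beta(M)=2$; $F(M)$ is a linear subspace.
\end{lemma}

\begin{proof}
The first condition implies the second by the preceding paragraph, and the second implies the last two. If $k(M)>1$, some $A_\xi$ has eigenvalues $\lambda\ne\mu$. Then an index between $0$ and $m$ occurs, so $\beta(M)>2$. Also $E(\xi,\lambda)-E(\xi,\mu)$ is a nonzero multiple of $e_x\in\Omega$, so $F$ is not linear.
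\end{proof}

\section{Reduction to critical manifolds}\label{Reduction}

Let $v\in F$, and let $Z$ be a \emph{critical manifold} of $f_v$, meaning a component of its critical set. Then $\dim Z\ge1$. Choose a small tubular neighborhood $T$ of $Z$ in $M$. For $v'$ near $v$, the restriction of $f_{v'}$ to the fiber of $T$ over $z$ has exactly one critical point $j_{v'}(z)$, by the implicit function theorem. The embedding $j_{v'}:Z\to T$ identifies the critical points of $f_{v'}\circ j_{v'}$ with those of $f_{v'}$ in $T$. It preserves nullities and shifts indices by a constant. Since $df_v=0$ along $Z$, the functions
\begin{equation}\label{h}
h_{\eps,q}=\eps^{-1}\bigl(f_{v+\eps q}\circ j_{v+\eps q}-f_v(Z)\bigr),\qquad h_{0,q}=f_q|_Z,
\end{equation}
depend smoothly on $(\eps,q)$ near $\{0\}\times V$.

Let $K_v$ be the \emph{tangent cone} of $F$ at $v$. It consists of the limits of sequences $q_i$ such that $v+\eps_iq_i\in F$ for some $\eps_i\downarrow0$.

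\begin{proposition}\label{cone}
For $v\in F$, every critical manifold $Z$ of $f_v$ is totally focal, and $F(Z)=K_v$. In particular, $\beta(Z)$ is the same for all of them.
\end{proposition}

\begin{proof}
Suppose that $f_q|_Z$ has a nondegenerate critical point. Then so has $h_{\eps,q'}$ for $(\eps,q')$ near $(0,q)$. By Lemma~\ref{basic}(ii), $v+\eps q'\in\Omega$ when $\eps>0$. Hence $q\notin K_v$.

Suppose that $f_q|_Z$ has a degenerate critical point $z$. For small $\delta>0$, the functions $f_{q\pm\delta e_z}|_Z$ have nondegenerate critical points of different indices at $z$. The map $u\mapsto d(f_u|_Z)_z$ is an isomorphism from $T_zZ\times\{0\}$ to $T^*_zZ$. So for small $\eps$ and $|t|\le\delta$ there is a continuous $u(\eps,t)$, with $u(0,t)=0$, such that $z$ is critical for $h_{\eps,q'}$, where $q'=q+te_z+u(\eps,t)$. The indices at $t=\pm\delta$ differ, so $v+\eps q'\in F$ for some $t$. Letting $\eps$ and then $\delta$ tend to zero gives $q\in K_v$.

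These two statements prove the first assertion. The second follows from Lemma~\ref{basic}(iii), applied to $Z$.
\end{proof}

Everything proved for $M$ therefore applies to $Z$. If $B$ is a small ball about $v$, then $B\cap\Omega$ is connected. Taking $q\notin K_v$ in \eqref{h}, we see that $f_{v'}$ has exactly $\beta(Z)$ critical points in $T$ for every $v'\in B\cap\Omega$.

\begin{lemma}\label{trivial}
The covering $E:N\setminus C\to\Omega$ is trivial.
\end{lemma}

\begin{proof}
Let $D$ be the closed set of $v$ for which $f_v$ has a critical point of nullity at least two. Its codimension is at least three, by the dimension count in Lemma~\ref{basic}(ii). If $v\in F\setminus D$, the critical manifolds are circles. Near each circle a nearby Morse function has two critical points, which are distinguished by their indices. So the covering is trivial over the connected set $B\cap\Omega$. It therefore extends to a covering of $V\setminus D$, which is simply connected.
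\end{proof}

We denote the components of $N\setminus C$ by $U_w$, $w\in W$, and call the elements of $W$ \emph{sheets}. A sheet $w$ gives a critical point $x_w(v)$ of $f_v$ that depends smoothly on $v\in\Omega$ and has constant index. There is one sheet $w_-$ of index $0$ and one sheet $w_+$ of index $m$. The map $(\xi,a)\mapsto(-\xi,-a)$ induces an involution $\iota$ of $W$, with
\begin{equation}\label{iota}
x_{\iota w}(-v)=x_w(v),\qquad\iota w_-=w_+.
\end{equation}

For $v$, $Z$, $T$ and $B$ as above, the \emph{cluster} of $Z$ is the set of $w$ such that $x_w(B\cap\Omega)\subset T$. The clusters of the critical manifolds of $f_v$ partition $W$, and each has $\beta(Z)\ge2$ elements. For $q\notin K_v$ and $w$ in the cluster of $Z$, the point $x_w(v+\eps q)$ converges to a critical point of $f_q|_Z$ as $\eps\downarrow0$. This gives a bijection between the cluster and the set of sheets of $Z$. It is locally constant in $q$, hence independent of $q$, and we use it to identify the two sets. In particular, the extreme indices in the cluster differ by $\dim Z$.

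\begin{definition}\label{regular}
A point $v\in F$ is \emph{regular} if $K_v$ is a linear subspace. By Lemma~\ref{round} and Proposition~\ref{cone}, this means that one, and then every, critical manifold of $f_v$ is a round sphere. The clusters are then pairs, and $s_v$ denotes the involution of $W$ that exchanges the members of each pair. Let $S$ be the set of all these involutions, and let $G$ be the group of permutations of $W$ that they generate.
\end{definition}

Regularity depends only on the set $F$. So a regular point $q$ of $K_v$ is regular for every critical manifold $Z$ of $f_v$. The resulting involutions of the clusters combine to give an involution $s_{v,q}$ of $W$.

\begin{lemma}\label{perturb}
Let $v\in F$, and let $q$ be a regular point of $K_v$. Let $Z$ be a critical manifold of $f_v$, and let $Y$ be a critical sphere of $f_q|_Z$, with cluster $\{w,w'\}$. Let $v'=v+\eps q'$, where $\eps>0$ and $(\eps,q')$ is sufficiently close to $(0,q)$.
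\begin{enumerate}
\item[(i)] If $v'\in\Omega$, the critical points of $f_{v'}$ near $Y$ are $x_w(v')$ and $x_{w'}(v')$.
\item[(ii)] If $v'\in F$, then $v'$ is regular, $s_{v'}=s_{v,q}$, and the critical set of $f_{v'}$ near $Y$ is a sphere homologous to $Y$ in $M$.
\end{enumerate}
In particular, the regular points form an open subset of $F$, on which $s_v$ and the homology classes of the critical spheres are locally constant.
\end{lemma}

\begin{proof}
For $(\eps,q')$ in a small ball about $(0,q)$, the critical points of $h_{\eps,q'}$ stay in disjoint neighborhoods of the critical spheres of $f_q|_Z$. The part of the ball where $\eps>0$ and $v'\in\Omega$ is connected. So the sheets that occur near $Y$ are always the same. Letting $\eps\downarrow0$ with $q'\notin K_v$ fixed proves (i).

If $v'\in F$, the clusters of the critical manifolds of $f_{v'}$ near $Y$ partition $\{w,w'\}$. Hence there is just one such manifold $Y'$, and $\beta(Y')=2$. Its dimension is the difference of the two indices, which is $\dim Y$. Applying the construction preceding \eqref{h} once more, now to $h_{\eps,q'}$ near $Y$, we find that $Y'$ lies in a submanifold isotopic to $Y$. So $Y'$ equals that submanifold. As this holds for all $Z$ and $Y$, (ii) follows. The last assertion is the case $v=0$, $Z=M$.
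\end{proof}

\begin{lemma}\label{rank}
Suppose $(\xi,\lambda)\in C$, with $\xi\in\nu_x$, lies on a submanifold $R\subset N$ of codimension $c$ along which the nullity is constant. Let $v=E(\xi,\lambda)$, and let $Z$ be the critical manifold of $f_v$ through $x$. Then the image of $dE$ at $(\xi,\lambda)$ consists of all $q$ for which $x$ is critical for $f_q|_Z$, and $dE(TR)\subset V_0(Z)$ there. Consequently $k(Z)\le c$.
\end{lemma}

\begin{proof}
Consider a smooth curve in $N$ through $(\xi,\lambda)$, and write its image under $E$ as $v+tq(t)$. The curve determines critical points $z(t)$ of $h_{t,q(t)}$ tending to $x$. Hence $x$ is critical for $f_{q(0)}|_Z$. This gives one inclusion, and both spaces have dimension $n+1-\dim Z$. If the curve lies in $R$, the Hessians at $z(t)$ have nullity $\dim Z$ and so vanish. Then the Hessian of $f_{q(0)}|_Z$ at $x$ vanishes, and $q(0)\in V_0(Z)$.
\end{proof}

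Let $g$ be the largest number of distinct eigenvalues of a shape operator. Call $\xi$ \emph{generic} if $A_\xi$ has $g$ distinct eigenvalues $\lambda_1>\dots>\lambda_g$. The other normal vectors form a closed semialgebraic set $\Sigma$, defined by the linear dependence of $I,A_\xi,\dots,A_\xi^{g-1}$. By analyticity, $\Sigma$ is nowhere dense.

Over the generic vectors, $C$ is a smooth hypersurface with locally constant nullity. So for generic $\xi\in\nu_x$ each $E(\xi,\lambda_j)$ is regular, by Lemmas~\ref{rank} and~\ref{round}. Let $s_j\in S$ be its involution, and let $c_j\in H_*(M)$ be the class of its critical sphere through $x$. We call $(s_1,\dots,s_g)$ the \emph{word} of $\xi$. The word and the classes are locally constant on $\nu\setminus\Sigma$.

The \emph{ray} of $\xi$ is the path $(\xi,a)$, with $a$ decreasing from $+\infty$ to $-\infty$. The index increases at each $\lambda_j$, and the sheets on the two sides belong to one cluster. So the ray visits the sheets
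\begin{equation}\label{ray}
w_-,\quad s_1w_-,\quad s_2s_1w_-,\quad\dots,\quad s_g\cdots s_1w_-=w_+.
\end{equation}
Every $U_w$ is open and therefore meets a generic ray. Hence $G$ is transitive on $W$.

\begin{remark}\label{edge}
If $s\in S$ and $sw$ has larger index than $w$, then some generic ray passes from $w$ to $sw$ by the letter $s$. To see this, write $s=s_v$ and $v=E(\xi_0,\lambda)$, with $\xi_0$ based on the critical sphere whose cluster is $\{w,sw\}$. By Lemma~\ref{perturb}, any generic $\xi$ close to $\xi_0$ will do.
\end{remark}

\section{A criterion in terms of the group $G$}\label{Criterion}

We first obtain transnormality in the sense of Robertson \cite{Ro}. Carter and West \cite{CW4} related that notion to isoparametric submanifolds.

\begin{lemma}\label{trans}
Suppose that $G$ acts simply transitively on $W$ and contains $\iota$. If $x,y\in M$ and $y-x\in\nu_x$, then $\nu_x=\nu_y$ as subspaces of $\R^n$.
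\end{lemma}

\begin{proof}
For $\zeta,\eta$ in a common normal space $\nu_{x'}$, put $p=x'+\zeta$ and consider the path
\begin{equation}\label{path}
(\zeta\cos t+\eta\sin t,\ \cos t)\in N,\qquad0\le t\le\pi.
\end{equation}
As a function of $(x',\zeta,\eta,t)$, this is a submersion for $0<t<\pi$. The part of $C$ over $\Sigma$ has codimension at least two in $N$. So, for a dense set of $(x',\zeta,\eta)$, the path meets $C$ transversally, only over generic vectors, and at finitely many times, none equal to $0$, $\pi/2$ or $\pi$. Since $C$ is a cone, we may also take $|\eta|=1$.

Let $v(t)$ be the image of such a path under $E$, and let $s_1,\dots,s_l$ be the involutions at the crossings. The index changes at each crossing, so the sheet changes by the corresponding involution. The path ends at the negative of its initial point. If it starts in the sheet $w$, then $s_l\cdots s_1w=\iota w$. The hypothesis now gives
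\begin{equation}\label{product}
s_l\cdots s_1=\iota.
\end{equation}

We follow a second critical point $y(t)$ of $f_{v(t)}$. It starts in the sheet $w_-$, and after the $i$th crossing it lies in the sheet $s_i\cdots s_1w_-$. By \eqref{product} and \eqref{iota}, $y(\pi)=y(0)$, the point of $M$ nearest to $p$. For $\sigma=\tan t$ we have $v(t)=(\cos t)\,e_{p+\sigma\eta}$. Put
\[
r(\sigma)=|p+\sigma\eta-y(t)|.
\]
Then $r(0)=\dist(p,M)$, whether we use $t=0$ or $t=\pi$. At a crossing, $y(t)$ approaches the same critical sphere from both sides, so $r$ extends continuously to $\R$. Between crossings $(r^2)'=2\langle p+\sigma\eta-y(t),\eta\rangle$, because $y(t)$ is critical. Therefore $r$ is $1$-Lipschitz on $\R$.

Since $y(t)$ is continuous at $\pi/2$, we have
\[
r(\pm\sigma)=\sigma\pm\langle p-y(\pi/2),\eta\rangle+o(1)\qquad(\sigma\to+\infty).
\]
So $r(\sigma)+r(-\sigma)-2\sigma\to0$. For $0<\delta<\sigma$, the Lipschitz bound gives $r(\sigma)\le r(\delta)+\sigma-\delta$ and $r(-\sigma)\le r(0)+\sigma$. Adding these and passing to the limit,
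\begin{equation}\label{ineq}
r(\delta)\ge\delta-\dist(p,M).
\end{equation}

Now let $x,y$ be as in the lemma, and let $\eta_0\in\nu_x$ be a unit vector. Since $e_y\in\Omega$, there is $\delta>0$ such that no focal point lies within $2\delta$ of $y$. Let $(x',p,\eta)$ tend to $(x,y,\eta_0)$ through data as above. Eventually there is no crossing with $0\le\sigma\le\delta$, so $r(\delta)=\dist(p+\delta\eta,M)$. Then \eqref{ineq} yields $\dist(y+\delta\eta_0,M)\ge\delta$. Thus $y$ is a nearest point to $y+\delta\eta_0$, and $\eta_0\in\nu_y$.
\end{proof}

\begin{theorem}\label{crit}
If $G$ acts simply transitively on $W$ and contains $\iota$, then $M$ is isoparametric.
\end{theorem}

\begin{proof}
The critical points $y_w(x)=x_w(e_x)$ of $L_x$ depend smoothly on $x\in M$, and $y_{w_-}(x)=x$. By Lemma~\ref{trans}, they all have the affine normal space $x+\nu_x$. So $\xi_w(x)=y_w(x)-x$ is a normal field. It is parallel, since $dy_w(X)-X\in T_xM$ for $X\in T_xM$. Define parallel normal fields by
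\[
n_{w_-}=0,\qquad n_w=2\xi_w/|\xi_w|^2\quad(w\ne w_-).
\]

The nonfocal points $p'$ are dense in $x+\nu_x$, and for each of them the critical points of $L_{p'}$ are exactly the $\beta(M)$ points $y_w(x)$. Let $\lambda\ne0$ be an eigenvalue of $A_\xi$, $\xi\in\nu_x$, and put $p=x+\xi/\lambda$. Let $Z$ be the critical manifold of $L_p$ through $x$. Letting $p'\to p$, we see that every neighborhood of $Z$ contains at least two of the $y_w(x)$. Hence $Z$ contains some $y_w(x)\ne x$. Then $|p-x|=|p-y_w(x)|$, which says $\lambda=\langle\xi,n_w\rangle$.

Thus every eigenvalue of $A_\xi$ is one of the numbers $\langle\xi,n_w\rangle$. By continuity, the eigenvalues are constant along any parallel normal field. Moreover, $\nu_x$ is covered by the finitely many algebraic sets defined by polynomial identities in $\lambda$ of the form
\[
\det(\lambda I-A_\xi)=\prod_w(\lambda-\langle\xi,n_w\rangle)^{m_w},\qquad\sum_wm_w=m.
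\]
So one such identity holds on all of $\nu_x$. Motzkin and Taussky \cite{MT} proved that real symmetric matrices $A$ and $B$ commute if the eigenvalues of $sA+tB$ are linear forms in $(s,t)$. Therefore the shape operators commute, and the normal bundle is flat by the Ricci equation.
\end{proof}

\section{Compact totally focal submanifolds}\label{Compact}

The main theorem will be proved by induction on dimension. In Lemma~\ref{cross} and Propositions~\ref{connected} and~\ref{disconnected}, we assume that it holds in dimensions less than $m$, and that $M$ is not a round sphere. The $\xi$ for which $A_\xi$ is scalar then form a subbundle $\nu^0\subset\Sigma$ of codimension $k(M)-1\ge1$ in $\nu$.

We need the following results of M\"unzner \cite{Mu} on a compact connected isoparametric hypersurface $Z$ of a sphere, with $d$ distinct principal curvatures. Its focal set in the sphere is the union of two disjoint connected submanifolds. Each normal great circle meets the focal set in $2d$ points, which lie alternately on the two submanifolds. Finally, $\beta(Z)=2d$.

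Call $\xi_0\in\Sigma\setminus\nu^0$ \emph{ordinary} if, near $\xi_0$, the set $\Sigma$ is a smooth hypersurface along which the multiplicities are constant. The remaining points of $\Sigma\setminus\nu^0$ lie in a closed semialgebraic set of codimension at least two in $\nu$.

\begin{lemma}\label{cross}
Let $\xi(t)$ cross $\Sigma$ transversally at an ordinary point $\xi_0=\xi(0)$. For small $t\ne0$, divide the word of $\xi(t)$ into blocks, one for each eigenvalue of $A_{\xi_0}$. For corresponding blocks with $t>0$ and $t<0$, one of the following holds.
\begin{enumerate}
\item[(i)] Both consist of the same single letter, with the same homology class.
\item[(ii)] They are the alternating words $(s,s',\dots)$ and $(s',s,\dots)$ of length $d\ge2$, where $d$ is the order of $ss'$ in $G$, and they have the same homology classes in opposite orders. Moreover, $s$ and $s'$ preserve the clusters of some $v\in F\setminus V_0(M)$.
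\end{enumerate}
\end{lemma}

\begin{proof}
Let $\lambda$ be an eigenvalue of $A_{\xi_0}$, $\xi_0\in\nu_x$. Put $v=E(\xi_0,\lambda)$, and let $Z$ be the critical manifold of $f_v$ through $x$. Since $\xi_0\notin\nu^0$, we have $\dim Z<m$ and $v\notin V_0(M)$. Lemma~\ref{rank}, with $R$ the graph of the eigenvalue over $\Sigma$, gives $k(Z)\le2$.

If $k(Z)=1$, then $v$ is regular and only two indices occur near $(\xi_0,\lambda)$. So the eigenvalue does not split, and (i) follows from Lemma~\ref{perturb}.

Suppose $k(Z)=2$. By the induction hypothesis $Z$ is isoparametric, and being compact it lies in a sphere \cite{Te}. So it is an isoparametric hypersurface of a round sphere, with $d\ge2$ principal curvatures. We may regard $V/V_0(Z)$ as the space of linear height functions on that sphere. Then $K_v\setminus V_0(Z)$ is the union of two connected sets $\Phi$ and $\Phi'$, the preimages of the open cones over the focal submanifolds. These are exactly the regular points of $K_v$, because the multiplicities of the hypersurface $Z$ are constant and $Z$ is not round.

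By the last assertion of Lemma~\ref{perturb}, applied to each critical manifold of $f_v$, the involution $s_{v,u}$ has constant values $s$ for $u\in\Phi$ and $s'$ for $u\in\Phi'$. Let $Z'$ be any critical manifold of $f_v$. Its cluster has $\beta(Z')=\beta(Z)=2d$ elements, by Proposition~\ref{cone}. The involutions $s$ and $s'$ have no fixed points, and they generate a transitive group on the cluster, by \eqref{ray} for $Z'$. So every cluster is a cycle of length $2d$ with edges labelled alternately $s$ and $s'$. Hence $ss'$ has order $d$ on $W$.

It remains to read off the blocks. Write
\[
E(\xi(t),\lambda+t\alpha)=v+t\bigl(q+\alpha e_x+O(t)\bigr).
\]
By Lemma~\ref{rank}, the vectors $q$ and $e_x$ span, modulo $V_0(Z)$, the plane of the normal great circle of $Z$ at $x$. So $q+\alpha e_x\in K_v$ for exactly $d$ values $\alpha_1>\dots>\alpha_d$. With $q_j=q+\alpha_je_x$, the vectors
\begin{equation}\label{cyclic}
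q_1,\dots,q_d,\ -q_1,\dots,-q_d
\end{equation}
lie alternately in $\Phi$ and $\Phi'$.

The eigenvalues of $A_{\xi(t)}$ near $\lambda$ have the form $\lambda+t\alpha$ with $\alpha$ bounded. By \eqref{h}, these numbers $\alpha$ can accumulate only at the $\alpha_j$ as $t\to0$. There is at least one near each $\alpha_j$, since the index changes there. There is at most one, by Lemma~\ref{perturb}(i) with $\eps=|t|$. Thus each block has $d$ letters. By Lemma~\ref{perturb}(ii), the letters and classes are those belonging to $q_1,\dots,q_d$ for $t>0$, and those belonging to $-q_d,\dots,-q_1$ for $t<0$. The first letters differ, by \eqref{cyclic}. The functions $f_{q_j}|_Z$ and $f_{-q_j}|_Z$ have the same critical sphere through $x$. This proves (ii).
\end{proof}

Let $\Gamma$ be the Coxeter group with generating set $S$ and relations $s^2=1$, together with $(ss')^d=1$ for each pair that occurs in Lemma~\ref{cross}(ii). It acts on $W$ through a homomorphism onto $G$.

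For $w\ne w_-$, let $O_w$ be the open set of $\xi\in\nu\setminus\nu^0$ whose rays meet $U_w$. For generic $\xi\in O_w$, let $s_1,\dots,s_j$ be the letters passed before the ray enters $U_w$. Two generic vectors in one component of $O_w$ can be joined in $O_w$ by a path that meets $\Sigma$ only transversally and at ordinary points. At such a point, $s_1,\dots,s_j$ is a union of blocks. By Lemma~\ref{cross},
\begin{equation}\label{gamma}
\gamma(w)=s_j\cdots s_1\in\Gamma\quad\text{and}\quad\ell(w)=j
\end{equation}
depend only on the component of $O_w$. Put $\gamma(w_-)=1$ and $\ell(w_-)=0$.

Only the indices $0$ and $m$ occur over $\nu^0$. So for $w\ne w_\pm$ the set $O_w$ is the whole projection of $U_w$, and it is connected. On the other hand, $O_{w_+}=\nu\setminus\nu^0$. There are accordingly two cases. In the first, we use curvature spheres as linking cycles, as in Thorbergsson \cite{Th1} and Hsiang, Palais and Terng \cite{HPT}.

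\begin{proposition}\label{connected}
If $\nu\setminus\nu^0$ is connected, then $G$ acts simply transitively on $W$ and contains $\iota$.
\end{proposition}

\begin{proof}
Here $\gamma$ and $\ell$ are defined on all of $W$. Remark~\ref{edge} gives
\begin{equation}\label{equiv}
\gamma(sw)=s\gamma(w),\qquad\ell(sw)=\ell(w)\pm1\qquad(s\in S).
\end{equation}
Since $\gamma(w_-)=1$ and $\gamma(w)w_-=w$, the map $\gamma:W\to\Gamma$ is an equivariant bijection. So $\Gamma$ is finite and acts simply transitively, and we identify it with $G$. By \eqref{gamma} and \eqref{equiv}, $\ell(w)$ is the word length of $\gamma(w)$. Hence $\gamma_0=\gamma(w_+)$ is the longest element, and the word of each generic $\xi$ is a reduced expression for it. We recall from \cite{Hu} that $\gamma_0^2=1$, that $\gamma_0S\gamma_0=S$, and that the reflections
\[
t_j=s_1\cdots s_{j-1}s_js_{j-1}\cdots s_1,\qquad1\le j\le g,
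\]
of a reduced word are distinct. We shall show that $\iota=\gamma_0$.

The change of blocks in Lemma~\ref{cross}(ii) reverses the order of the $t_j$ within the block and leaves the others unchanged. It does the same to the classes $c_j$. So the set of pairs $(t_j,c_j)$ is the same for all generic $\xi$, and we may write $c_j=c(t_j)$. The function $c$ is defined on all of $S$, since each $s\in S$ is a first letter, by Remark~\ref{edge}.

We claim that $c$ is injective on $S$. Choose $v\in\Omega$ outside $E(\Sigma\times\R)$. For $s\in S$, write $v=E(\xi,a)$ with $(\xi,a)\in U_{sw_-}$ and $\xi\in\nu_x$. Since $\ell(sw_-)=1$ and $\gamma(sw_-)=s$, we have $\lambda_1>a>\lambda_2$ and $s_1=s$. Let $Y$ be the critical sphere through $x$ belonging to $E(\xi,\lambda_1)$, so that $[Y]=c(s)$. By \eqref{E},
\[
f_v(y)=f_v(x)-(\lambda_1-a)|y-x|^2\qquad(y\in Y),
\]
and $T_xY$ is the negative eigenspace of the Hessian of $f_v$. Thus $Y$ is a linking cycle for the critical point $x=x_{sw_-}(v)$. That is, it is a cycle in the sublevel set of $x$ that generates the local homology at $x$. Linking cycles of distinct critical points of a perfect Morse function are linearly independent in $H_*(M)$. This proves the claim.

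Let $s\in S$ be the first letter of the word of $\xi$. We have $E(-\xi,-\lambda_1)=-E(\xi,\lambda_1)$, and $s_{-v}=\iota s_v\iota$ for regular $v$, by \eqref{iota}. So the last letter of the word of $-\xi$ is $\iota s\iota\in S$, and its class is $c(s)$. For any generic word, $t_g=\gamma_0s_g\gamma_0$. Therefore
\[
c(\gamma_0\iota s\iota\gamma_0)=c(s),
\]
and the claim gives $\gamma_0\iota s\iota\gamma_0=s$. So the permutation $\gamma_0\iota$ commutes with the transitive group $G$. It fixes $w_-$, and hence it is the identity.
\end{proof}

\begin{proposition}\label{disconnected}
If $\nu\setminus\nu^0$ is disconnected, then $G$ acts simply transitively on $W$ and contains $\iota$.
\end{proposition}

\begin{proof}
There are two components, $\nu_1$ and $\nu_2=-\nu_1$. They give two values $\gamma_1,\gamma_2$ of $\gamma(w_+)$. For $s\in S$ we have $sw_-\ne w_+$, because $M$ is not a round sphere. So $S$ is the disjoint union of the nonempty sets
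\[
S_i=\{s\in S:O_{sw_-}\subset\nu_i\},\qquad i=1,2.
\]

Let $s,s',v$ be as in Lemma~\ref{cross}(ii). Then $sw_-$ and $s'w_-$ lie in the cluster of one critical manifold $Z'$ of $f_v$. The part of $E^{-1}(v)$ over $Z'$ is connected. It misses $\nu^0\times\R$, since a degenerate scalar Hessian is zero, while $v\notin V_0(M)$. It also meets the closures of $U_{sw_-}$ and $U_{s'w_-}$. Hence $s$ and $s'$ belong to the same $S_i$. It follows that $\Gamma$ is the free product of the subgroups generated by $S_1$ and $S_2$.

Let $X\subset\Gamma$ be the finite set of all values of $\gamma$. By Remark~\ref{edge}, $X$ contains $S$, and left multiplication by an element of $S$ maps $X\setminus\{\gamma_1,\gamma_2\}$ into $X$. Suppose that $S_1$ contains $s\ne s'$, and let $t\in S_2$. The three sequences
\[
s,\ ts,\ sts,\dots;\qquad s',\ ts',\ s'ts',\dots;\qquad t,\ st,\ tst,\dots
\]
are infinite and pairwise disjoint in the free product. Each starts in $X$, so each must contain $\gamma_1$ or $\gamma_2$. This is impossible. Thus $S_1$ has one element, and so has $S_2$.

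Consecutive letters of a word are different, since the index increases along a ray. So all generic vectors in $\nu_i$ have the alternating word of length $g$ that begins in $S_i$. For generic $\xi$, the rays of $\xi$ and $-\xi$ therefore visit all the sheets, and they share only $w_\pm$. So $W$ is a cycle of length $2g$ with alternately labelled edges, and $G$ is a dihedral group of order $2g$ acting simply transitively. An alternating word of length $g$ sends each vertex to the opposite one. So does $\iota$, which takes the $j$th sheet of the ray of $\xi$ to the $(g-j)$th sheet of the ray of $-\xi$, for $0\le j\le g$. Hence $\iota\in G$.
\end{proof}

\begin{theorem}\label{main}
Every compact connected totally focal submanifold embedded in $\R^n$ is isoparametric.
\end{theorem}

\begin{proof}
We use induction on the dimension. Points and round spheres are isoparametric. For any other $M$, Propositions~\ref{connected} and~\ref{disconnected} show that Theorem~\ref{crit} applies.
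\end{proof}

\begin{corollary}
A compact connected totally focal submanifold of positive dimension is congruent to a product of round spheres, isoparametric hypersurfaces of spheres, and principal orbits of isotropy representations of symmetric spaces.
\end{corollary}

\begin{proof}
Within its affine span, a compact isoparametric submanifold is a product of full irreducible ones, each lying in a sphere \cite{Te}. By Thorbergsson \cite{Th2}, the factors of codimension at least three are principal orbits of the kind stated.
\end{proof}

\begin{remark}\label{noncompact}
Compactness cannot be weakened to properness. Let $P_0,\dots,P_l$, $l\ge1$, be symmetric operators on $\R^{2r}$ with $P_iP_j+P_jP_i=2\delta_{ij}I$. For $z\in S^l$, the operator $\Pi_z=\frac12(I+\sum z_iP_i)$ is an orthogonal projection of rank $r$. Consider the connected, properly embedded submanifold
\[
M=\{(z,u)\in S^l\times\R^{2r}:\Pi_zu=u\}\subset\R^{l+1}\times\R^{2r}.
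\]
For $l=r=1$ this is the familiar taut M\"obius band in $\R^4$. On $M$,
\[
L_{(p,q)}(z,u)=|u-\Pi_zq|^2-\langle z,b\rangle+\text{const},\qquad b_i=2p_i+\tfrac12\langle P_iq,q\rangle.
\]
If $b\ne0$, there are two critical points, both nondegenerate. If $b=0$, the critical set is diffeomorphic to $S^l$, and all its points are degenerate. So $M$ is totally focal.

A complete noncompact isoparametric submanifold splits off a Euclidean factor \cite{Te}, and so it is invariant under a nonzero translation. But a translation preserving $M$ has the form $(0,u)$ with $\Pi_zu=u$ for all $z$, and $\Pi_z+\Pi_{-z}=I$ then gives $u=0$. Hence $M$ is not isoparametric.
\end{remark}

\end{document}
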